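\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{propCL}{Property CL}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ad}{ad}

\newcommand\R{\mathbb R}
\newcommand\N{\mathbb N}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\E{\mathbb E}
\newcommand\PP{\mathbb P}
\newcommand\DD{\mathbb D}
\newcommand\e{\mathrm e}
\newcommand\cA{\mathcal A}
\newcommand\cE{\mathcal E}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cJ{\mathcal J}
\newcommand\cN{\mathcal N}
\newcommand\cS{\mathcal S}
\newcommand\cV{\mathcal V}
\newcommand\eps{\varepsilon}
\newcommand\La{\Lambda}
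\newcommand{\abs}[1]{\left\lvert #1\right\rvert}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\loc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\scal}[1]{\left\langle #1\right\rangle}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\pa}[1]{\left(#1\right)}

\begin{document}

\title[Localization at all energies in the random XXZ chain]{Localization at all energies in the random XXZ spin chain on superpolynomial scales}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We consider the XXZ spin chain in a random field of strength $W$, with no other source of randomness. For every $p$ and all large $W$ we prove that, with probability at least $1-W^{-p}$, a chain of length up to $W^p$ is completely localized: it is diagonalized by a unitary that preserves locality up to exponentially small errors. There is no restriction on the energy and no hypothesis on level statistics. For chains of arbitrary length it follows that, up to time $\exp(W^p)$ and in every initial state, information spreads at most logarithmically, typical spins keep their orientation, and only a bounded amount of energy or spin crosses a typical bond. The results cover the random field Heisenberg chain. They show that the linear drift of the critical disorder with the length, and the exponential growth of the relaxation time with the disorder, both observed numerically, cannot persist asymptotically. Localization at fixed $W$ for all lengths and all times is not proved.
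\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We consider the XXZ spin chain in a strong random magnetic field and ask how much of its spectrum is localized. We show that all of it is, on length scales exceeding any given power of the disorder strength $W$.

A single particle in a strong random potential does not move far \cite{And}. It has been predicted that this remains true for interacting particles at positive energy density \cite{GMP,BAA}. In its strongest form, many-body localization (MBL) means that the Hamiltonian is diagonalized by a quasi-local unitary, and so has a complete set of quasi-local integrals of motion \cite{SPA,HNO}; see \cite{Huv} for a recent introduction.

The standard testing ground is the random field XXZ chain, in particular at the Heisenberg point, and there the prediction is disputed. For the sizes $L$ accessible to computation, the relaxation time grows like $\e^{cW}$, and the disorder needed to break ergodicity grows linearly in $L$ \cite{SBPV,SP}. If these laws held at all scales there would be no localized phase. It has also been argued that they are transient \cite{CC}.

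Most rigorous results for this model concern the bottom of the spectrum in the Ising phase. Localization in the droplet spectrum was proved by Elgart, Klein and Stolz \cite{EKS1} and by Beaud and Warzel \cite{BW}. In \cite{EKS2}, the starting point of the present work, Elgart, Klein and Stolz derived non-spreading of information, zero-velocity Lieb-Robinson bounds and dynamical clustering in that window, and pointed to extensive energies as the real issue. Elgart and Klein have since treated every fixed energy interval, with a disorder threshold that depends on the interval \cite{EK1,EK2}.

Much less is known without an energy cutoff. Imbrie \cite{Imb} derived MBL for a strongly disordered chain from a hypothesis on level spacings, which remains unproved. Without such a hypothesis, De Roeck, Huveneers, Meeus and Pro\'sniak \cite{DHMP} showed that local memory survives up to times $\exp(c(\ln W)^{2-\eps})$. The closest result to ours is due to De Roeck, Giacomin, Huveneers and Pro\'sniak \cite{DGHP}. They constructed a quasi-local diagonalization on an event of probability at least $\exp(-W^{-c'}L)$, for some $c'>0$, and deduced the absence of normal heat conduction. Their event is the absence of all resonances. Since first order resonances already have density of order $1/W$, no such event can be likely when $L\gg W$ (cf.\ \cite{SS}). These theorems are therefore compatible with a linear drift of the critical disorder, and with loss of local memory after a time $\e^{cW}$.

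In this paper we treat the resonances and go past that scale. Theorem~\ref{thmCL} gives complete localization, with high probability, up to length $W^p$ for every $p$. Thus the disorder needed to localize a chain of length $L$ is at most $L^{o(1)}$. For chains of any length we obtain a logarithmic light cone (Theorem~\ref{thmcone}) and absence of relaxation and transport (Theorem~\ref{thmmem}) up to time $\exp(W^p)$.

There are two obstacles. First, a chain of length $W^p$ contains many resonant spots, and two of them can exchange energy without flipping any spin whose own field could be used to detune the process. This is where \cite{Imb} needs its hypothesis. We use the fact that, with high probability, the resonances in a window of any fixed size span a space of dimension $O(p)$. They therefore mix at most $2^{O(p)}$ configurations, and a Cartan-type estimate separates the resulting levels, and their derivatives, by a power of $W$ that does not depend on the window. Perturbation theory can then be carried to an order that beats this power.

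Second, a KAM iteration loses a fixed amount of decay rate at each step, because some of the exponentially many transitions in an interval have exponentially small denominators. The initial rate is a small multiple of $\ln W$, while about $p\ln W$ steps are needed. We show that, for any given matrix element, an average site meets such denominators on only a bounded number of scales, and we build this information into the norm.

Iterated local rotations are the basis of \cite{Imb,DGHP}. From those papers we also take the idea that overlapping terms carry extra smallness, while nearly disjoint ones call for a joint probabilistic estimate. Discriminants were used to control level spacings by Imbrie and Mavi \cite{IM} and, together with Cartan's lemma, by Dietlein and Elgart \cite{DE}. Our proof does not invoke the theorems of these papers.

We do not prove MBL in the thermodynamic limit at fixed disorder. The threshold for $W$ depends on $p$, because the level spacing bound deteriorates with the number of resonances that may cluster. Our results also do not contain those of \cite{DGHP}, which hold on rare events for all lengths.

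Section~\ref{secmodel} contains the model and the statements, and Section~\ref{secprel} some tools. Short-range resonances are treated in Section~\ref{secres}, and the iteration is set up in Section~\ref{seciter}. Theorem~\ref{thmCL} is proved in Section~\ref{secCL}, and its dynamical consequences in Section~\ref{secdyn}.

\section{Model and results}\label{secmodel}

Intervals are intervals in $\Z$, and the length $\abs I$ is the number of sites. For a finite interval $\La$ let $\cH_\La=\bigotimes_{i\in\La}\C^2$. We write $\sigma_i^x,\sigma_i^y,\sigma_i^z$ for the Pauli matrices at $i$ and set $\cN_i=\frac12(1-\sigma_i^z)$. The joint eigenvectors $e_\xi$ of the $\cN_i$ are labeled by \emph{configurations} $\xi\in\set{0,1}^\La$. Matrix elements $X(\xi,\xi')$, the diagonal part $\diag X$, and the entries $D(\xi)$ of a diagonal operator refer to this basis.

Fix $\rho\ge1$. For $\gamma>0$ we consider
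\begin{equation}\label{H}
H^\La=\sum_{i\in\La}\omega_i\cN_i+\sum_{\set{i,i+1}\subset\La}\pa{G_i+\gamma Y_i},
\end{equation}
where:
\begin{enumerate}[(i)]
\item the $\omega_i$ are independent random variables in $[0,1]$ with densities bounded by $\rho$;
\item $G_i$ and $Y_i$ are nonrandom self-adjoint operators acting on the sites $i,i+1$, with $G_i$ diagonal, $\norm{G_i}\le\rho$ and $\norm{Y_i}\le1$.
\end{enumerate}
We write $H^\La=\sum_{i\in\La}h_i$ with $h_i=\omega_i\cN_i+G_i+\gamma Y_i$, the last two terms being omitted for $i=\max\La$. The disorder strength is $W=1/\gamma$.

The random XXZ chain, in the notation of \cite{EKS2}, is
\begin{equation}\label{XXZ}
\sum_i\Big[\tfrac14\pa{1-\sigma_i^z\sigma_{i+1}^z}-\tfrac1{4\Delta}\pa{\sigma_i^x\sigma_{i+1}^x+\sigma_i^y\sigma_{i+1}^y}\Big]+\lambda\sum_i\omega_i\cN_i .
\end{equation}
After division by $\lambda$ it has the form \eqref{H} with $\gamma=(\lambda\Delta)^{-1}$, for all $\Delta>0$ and $\lambda\ge1/(2\rho)$. This includes strong disorder at any anisotropy, such as the Heisenberg point $\Delta=1$, and strong anisotropy at fixed disorder. The signs of the couplings play no role.

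A local observable $X$ has support $\cS$, a finite interval, if it acts as the identity on the other spins. We set $\cS_r=\set{i:\dist(i,\cS)\le r}$. For $F\subset\Z$, $\Pi_F$ denotes the normalized partial trace over the spins outside $F$. It is a contraction, and $\Pi_FX$ acts only on $F$.

Complete localization of $H^\La$, with parameters $m$ and $\ell_*$, is the following property.

\begin{propCL}
The spectrum of $H^\La$ is simple, and there is a unitary $U$ on $\cH_\La$ such that $U^*H^\La U$ is diagonal and
\begin{equation}\label{CL}
\norm{U^*XU-\Pi_{\cS_r}(U^*XU)}\le\e^{-mr}\norm X
\end{equation}
for all local observables $X$ with support $\cS\subset\Z$ and all integers $r\ge\ell_*$. The same bound holds with $U$ and $U^*$ interchanged.
\end{propCL}

Here $U$ acts as the identity outside $\La$. The projections $U\cN_iU^*$ form a complete set of commuting quasi-local integrals of motion.

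\begin{theorem}[Complete localization]\label{thmCL}
For every $p\ge1$ there are positive constants $c,C,\ell_*,\gamma_0$, depending only on $p$ and $\rho$, such that the following holds if $\gamma\le\gamma_0$ and $\abs\La\le\gamma^{-p}$. With probability at least $1-\gamma^p$, $H^\La$ has Property CL with parameters $m=c\ln(1/\gamma)$ and $\ell_*$. Moreover, for each $i\in\La$,
\begin{equation}\label{close}
\norm{U\cN_iU^*-\cN_i}\le C\gamma^{1/2}
\end{equation}
outside an event of probability at most $C\gamma^{1/4}$.
\end{theorem}

In particular, for any $\eps>0$ the Heisenberg chain of length $L$ in a field of strength $L^\eps$ is completely localized with probability tending to one.

Property CL gives dynamical clustering, proved in \cite{EKS1} for droplet states, in every eigenstate.

\begin{corollary}[Dynamical clustering]\label{corclust}
Suppose $H^\La$ has Property CL. Let $X,X'$ be local observables whose supports lie in $\La$ at distance greater than $2r$, with $r\ge\ell_*$ an integer. Then every normalized eigenvector $\psi$ of $H^\La$ satisfies
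\[
\sup_{t\in\R}\abs{\langle\psi,\e^{itH^\La}X\e^{-itH^\La}X'\psi\rangle-\scal{\psi,X\psi}\scal{\psi,X'\psi}}\le4\e^{-mr}\norm X\norm{X'}.
\]
\end{corollary}

We now drop the restriction on the length. Let $H=H^{[-L,L]}$ and $\tau_t(X)=\e^{itH}X\e^{-itH}$. The following estimates are uniform in $L$. They are in operator norm, so they apply to every initial state. The constants again depend only on $p$ and $\rho$.

\begin{theorem}[Logarithmic light cone]\label{thmcone}
For every $p\ge1$ there are $c,\ell_*,\gamma_0>0$ such that for $\gamma\le\gamma_0$ and every interval $\cS\subset[-L,L]$, with probability at least $1-\gamma^p$,
\begin{equation}\label{cone}
\norm{\tau_t(X)-\Pi_{\cS_\ell}\tau_t(X)}\le\abs t\,\gamma^{c\ell}\norm X
\end{equation}
for all $X$ with support $\cS$, all $t\in\R$, and all integers $\ell_*\le\ell\le\gamma^{-p}$.
\end{theorem}

\begin{theorem}[Absence of relaxation and transport]\label{thmmem}
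For every $p\ge1$ there are $C,\gamma_0>0$ such that for $\gamma\le\gamma_0$, $T=\exp(\gamma^{-p})$ and $i\in[-L,L]$,
\begin{equation}\label{mem}
\E\Big(\sup_{\abs t\le T}\norm{\tau_t(\cN_i)-\cN_i}\Big)\le C\gamma^{1/4}.
\end{equation}
In addition, with probability at least $1-\gamma^p$, the energy $M=\sum_{k\le i}h_k$ to the left of $i$ satisfies
\begin{equation}\label{transp}
\sup_{\abs t\le T}\norm{\tau_t(M)-M}\le C.
\end{equation}
If each $Y_k$ commutes with $\cN_k+\cN_{k+1}$, as in the XXZ chain, the same holds for $M=\sum_{k\le i}\cN_k$.
\end{theorem}

Because $p$ is arbitrary, any power-law growth of the field removes the restriction on the time as well.

\begin{corollary}\label{corgrow}
Let $\lambda,\Delta,\eps>0$ be arbitrary, and replace $\omega_i$ by $(1+\abs i)^\eps\omega_i$ in \eqref{XXZ}. Almost surely, for every finite interval $\cS$ there is $\ell(\omega,\cS)<\infty$ such that
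\[
\norm{\tau_t(X)-\Pi_{\cS_\ell}\tau_t(X)}\le\abs t\,\e^{-\ell}\norm X
\]
for all $\ell\ge\ell(\omega,\cS)$, $t\in\R$, $X$ with support $\cS$, and $L$ with $\cS\subset[-L,L]$.
\end{corollary}

From now on $p$ and $\rho$ are fixed, $\Gamma=\ln(1/\gamma)$, and $\gamma$ is taken small after all other constants have been chosen. Constants $C$ may change from line to line. They never depend on $\gamma$, $\La$, or the step of the iteration.

\section{Preliminaries}\label{secprel}

\subsection{Local sums}
A \emph{local sum} is an operator together with a decomposition $X=\sum_IX_I$ over the subintervals of $\La$, where $X_I$ has support $I$. We call $\abs I$ the length of the term $X_I$. Operators assigned to the same interval are added. Unless stated otherwise, the commutator of two terms with intersecting intervals $I,J$ is assigned to $I\cup J$. For $\mu\ge0$ let
\[
\abs X_\mu=\sum_I\e^{\mu\abs I}\norm{X_I},\qquad
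\loc X_\mu=\max_i\sum_{I\ni i}\e^{\mu\abs I}\norm{X_I}\le\abs X_\mu .
\]
We write $H(z)$ for \eqref{H} with $\omega$ replaced by $z\in\C^\La$, and $\DD(w,r)=\set{z:\abs{z-w}_\infty<r}$. A local sum is \emph{analytic} if each $X_I$ is an analytic function of $(z_i)_{i\in I}$ and does not depend on the other variables.

The next lemma is standard; compare \cite{ADHH}.

\begin{lemma}\label{lemLie}
If $\eps>0$ and $\loc A_{\mu+\eps}\le\eps/4$, then
\[
\abs{\e^AX\e^{-A}-X}_\mu\le4\eps^{-1}\loc A_{\mu+\eps}\abs X_{\mu+\eps}.
\]
If the intervals of all terms of $X$ contain a site $i$, so do those of $\e^AX\e^{-A}$.
\end{lemma}

\begin{proof}
For $\nu\ge0$ and $\eps'>0$,
\[
\abs{[A,X]}_\nu\le2\loc A_\nu\sum_I\abs I\e^{\nu\abs I}\norm{X_I}\le\frac2{\e\eps'}\loc A_\nu\abs X_{\nu+\eps'}.
\]
Using this $k$ times with $\eps'=\eps/k$, and $(k/\e)^k\le k!$, we get $|\ad_A^kX|_\mu\le k!\,(2\loc A_{\mu+\eps}/\eps)^k\abs X_{\mu+\eps}$. Now sum the series $\sum_{k\ge1}\ad_A^kX/k!$.
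\end{proof}

\subsection{Partial traces}
We pass from commutators to local approximations by averaging, as in \cite{BHV}.

\begin{lemma}\label{lemtrace}
Let $m\ge2$ and let $U$ be a unitary on $\cH_\La$ with $\norm{[U^*\sigma_i^aU,\sigma_k^b]}\le\e^{-m\abs{i-k}}$ for $\abs{i-k}\ge\ell_*$ and $a,b\in\set{x,y,z}$. Then \eqref{CL} holds for $U$ and for $U^*$.
\end{lemma}

\begin{proof}
The normalized trace over the site $k$ is the average of the conjugations by $1,\sigma_k^x,\sigma_k^y,\sigma_k^z$. Hence
\begin{equation}\label{twirl}
\norm{Z-\Pi_FZ}\le\sum_{k\notin F}\max_b\norm{[Z,\sigma_k^b]}.
\end{equation}
Let $X$ have support $\cS$ and let $k\notin\cS_r$. Since $X$ commutes with $\Pi_{\Z\setminus\cS}Z$, applying \eqref{twirl} to $Z=U\sigma_k^bU^*$ gives
\[
\norm{[U^*XU,\sigma_k^b]}\le2\norm X\sum_{i\in\cS}\e^{-m\abs{i-k}}.
\]
A second application of \eqref{twirl} bounds the left side of \eqref{CL} by $4(1-\e^{-m})^{-2}\e^{-m(r+1)}\norm X\le\e^{-mr}\norm X$. The hypothesis is symmetric in $U$ and $U^*$.
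\end{proof}

\subsection{Eigenvalues of analytic matrices}
Suppose a self-adjoint matrix $M$ has simple spectrum, gaps at least $x$, and normalized eigenvectors $\phi_a$. If $\|\tilde M-M\|\le\eps x$ with $\eps\le1/100$, the corresponding Riesz projections $P_a$ of $\tilde M$ have rank one, and
\begin{equation}\label{Riesz}
\tilde\phi_a=\scal{\phi_a,P_a\phi_a}^{-1/2}P_a\phi_a\qquad\text{satisfies}\qquad\|\tilde\phi_a-\phi_a\|\le10\eps .
\end{equation}
These eigenvectors of $\tilde M$ are analytic in $\tilde M$, and orthonormal when $\tilde M$ is self-adjoint.

\begin{lemma}\label{lemCartan}
Let $N\ge2$ and $0<r\le\frac12$. Let $y_a,v_a$, $1\le a\le N$, be real numbers with $\abs{y_a},\abs{v_a}\le C_0$ and $\abs{v_a-v_b}\ge1/C_0$ for $a\ne b$. Let $M(t)$ be an $N\times N$ matrix, analytic for $\abs t<2r$ and self-adjoint for real $t$, with
\[
\norm{M(t)-M_0(t)}\le\eps r,\qquad M_0(t)=\diag(y_a+tv_a).
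\]
There are $\eps_0,C>0$, depending only on $N$ and $C_0$, such that the following holds for $\eps\le\eps_0$ and $0<x<1$. For $t\in[-\frac r2,\frac r2]$ outside a set of measure at most $Cr^{-1}x^{1/(2N^3)}$, the eigenvalues $E_a(t)$ of $M(t)$ satisfy
\begin{equation}\label{sep}
\abs{E_a(t)-E_b(t)}\ge x\quad\text{and}\quad\abs{E_a'(t)-E_b'(t)}\ge x\qquad(a\ne b).
\end{equation}
\end{lemma}

\begin{proof}
Let $\chi(t,E)=\det(E-M(t))$ and
\[
F(t)=\prod_{a\ne b}\big(\partial_t\chi(t,E_a)\,\partial_E\chi(t,E_b)-\partial_t\chi(t,E_b)\,\partial_E\chi(t,E_a)\big).
\]
This is a symmetric polynomial in the eigenvalues with analytic coefficients, so it is analytic. Where the spectrum is simple, $\partial_t\chi(t,E_a)=-E_a'\,\partial_E\chi(t,E_a)$, and therefore
\begin{equation}\label{F}
F=\prod_{a\ne b}(E_a'-E_b')(E_a-E_b)^{2N-2}.
\end{equation}
The corresponding function $F_0$ for $M_0$ is a polynomial of degree $d=2N(N-1)^2$.

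Choose a circle $\abs t=r'\in(\frac r2,r]$ at distance at least $r/(8N^2)$ from all crossings of the entries of $M_0$. Within distance $r/(16N^2)$ of this circle, the entries of $M_0$ are at least $r/(16N^2C_0)$ apart. For small $\eps$ the eigenvalues of $M$ are thus simple there, with $\abs{E_a-y_a-tv_a}\le\eps r$. By Cauchy's estimate, $\abs{E_a'-v_a}\le16N^2\eps$ on the circle. Hence $\abs{F-F_0}\le\frac12\abs{F_0}$ and $\abs F\ge r^d/C$ on the circle.

By Rouch\'e's theorem $F$ has at most $d$ zeros $t_k$ inside. The minimum principle for $F/\prod_k(t-t_k)$ gives $\abs{F(t)}\ge C^{-1}r^d\prod_k\abs{t-t_k}$ in the disc.

The spectrum is simple at all but finitely many $t\in[-\frac r2,\frac r2]$, and at these points all factors in \eqref{F} are bounded by $C$. So if \eqref{sep} fails at such a point, then $\prod_k\abs{t-t_k}\le Cxr^{-d}$. We may assume the right side is less than $1$, as otherwise there is nothing to prove. Then $t$ lies within $(Cx)^{1/d}/r$ of some $t_k$.
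\end{proof}

\section{Short-range resonances}\label{secres}

It is essential in the next proposition that $c_0$ and $K_0$ do not depend on $\ell_0$.

\begin{proposition}\label{propinit}
There are $c_0\in(0,1)$ and $K_0\ge1$, depending only on $p$, and an unbounded set of integers $\ell_0\in200\N$ for which the following holds, with $C$ and the smallness of $\gamma$ depending on $\ell_0$. Put $m_0=c_0\Gamma$ and $\kappa=\gamma^{K_0}$, and let $\ell_0\le\abs\La\le\gamma^{-p}$. There is an event $\cG$ with $\PP(\cG)\ge1-\gamma^{p+1}$ such that for each $w\in\cG$,
\[
U_0(z)^{-1}H(z)U_0(z)=D_0(z)+V_0(z)\qquad\text{on }\DD(w,\kappa).
\]
Here $D_0,V_0$ are analytic local sums. For real $z$ their terms are self-adjoint and $U_0$ is unitary. Furthermore:
\begin{enumerate}[(i)]
\item The terms of $D_0$ are diagonal, of length at most $\ell_0/200$ and norm at most $C$.
\item The terms of $V_0$ have length at least $\ell_0$, and $\abs{V_0}_{m_0}\le1$.
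\item For all $\xi\ne\xi'$ there is a site $i$ with $\abs{\partial_{z_i}(D_0(\xi)-D_0(\xi'))}\ge\kappa$ at $z=w$.
\item For real $z$, $U_0^*\sigma_i^aU_0$ is a local sum whose intervals contain $i$, and $\abs{U_0^*\sigma_i^aU_0}_{m_0}\le\e^{m_0\ell_0}$.
\item There is a set $R=R(\omega)\subset\La$, constant on dyadic cubes of side at most $\gamma$, such that $\PP(i\in R)\le C\gamma^{1/4}$, and $\norm{U_0\cN_iU_0^*-\cN_i}\le C\gamma^{1/2}$ for real $z$ and $i\notin R(w)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $q=\lceil8p\rceil+7$, let $n\ge4p$ be any integer, and set
\begin{gather*}
n_*=30(q+1)n,\qquad\ell_0=200n_*,\qquad\delta=\gamma^{1/4},\\
c_0=\frac n{8\ell_0}=\frac1{48000(q+1)},\qquad K_0=2\cdot8^q(2p+3)+1.
\end{gather*}
Write $H(z)=\cE(z)+\gamma Y$ with $Y=\sum_iY_i$. Thus $\cE$ is diagonal, with terms $z_i\cN_i$ and $G_i$.

\smallskip\noindent\emph{Step 1: resonances.}
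Partition $[0,1)^\La$ into \emph{coarse} dyadic cubes with side in $(\delta^2/2,\delta^2]$, and let $w^\circ$ be the center of the one containing $\omega$. A nonzero vector $\nu\in\set{0,\pm1}^\La$ supported in an interval of length at most $6n$ is \emph{resonant} if there are $\xi,\xi'$ with $\xi-\xi'=\nu$ and $\abs{\cE(\xi)-\cE(\xi')}<\delta$ at $w^\circ$. Let $R$ be the union of the supports of the resonant vectors.

If $\nu$ is resonant, then $\nu\cdot\omega$ lies within $2\delta$ of one of at most $C$ nonrandom numbers. Any $k$ linearly independent integer vectors have a $k\times k$ minor of modulus at least $1$. Integrating over the corresponding variables, we see that $k\le q+1$ given independent vectors are all resonant with probability at most $C\delta^k$. In particular $\PP(i\in R)\le C\delta$. Also, outside an event of probability $C\abs\La\delta^{q+1}\le C\gamma^{p+2}$,
\begin{equation}\label{rank}
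\begin{gathered}
\text{the resonant vectors supported in any interval of length at most $n_*$}\\
\text{span a space of dimension at most $q$.}
\end{gathered}
\end{equation}
We consider only coarse cubes satisfying \eqref{rank}.

The maximal intervals in $\set{i\in\La:\dist(i,R)\le6n}$ will be called \emph{blocks}. Every subinterval of length $30n$ of a block contains the support of a resonant vector. By \eqref{rank}, blocks therefore have length less than $n_*$.

\smallskip\noindent\emph{Step 2: a normal form.}
We work on $\DD(w^\circ,\delta/(12n))$, where $\abs{\cE(\xi)-\cE(\xi')}\ge\delta/2$ whenever $\xi-\xi'$ is nonzero, supported in an interval of length at most $6n$, and not resonant. For $g\in\C$ we seek $S(g)=\sum_{k=1}^{n-1}g^kS_k$ and expand
\[
\e^{S(g)}(\cE+gY)\e^{-S(g)}=\cE+\sum_{k\ge1}g^k\widehat H_k .
\]
For $k<n$ we have $\widehat H_k=[S_k,\cE]+Z_k$. Here $Z_1=Y$, and for $k\ge2$, $Z_k$ is a real linear combination of iterated commutators of $S_{k_1},\dots,S_{k_a}$, either with $\cE$ (where $a\ge2$ and $\sum k_l=k$) or with $Y$ (where $\sum k_l=k-1$).

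Define $S_k$ term by term. Divide the matrix elements of each term of $Z_k$ by $\cE(\xi)-\cE(\xi')$ if $\xi-\xi'$ is nonzero and not resonant, and replace them by $0$ otherwise. This enlarges the support by at most one site on each side. By induction, the terms of $Z_k$ and $S_k$ have lengths at most $6k-4$ and $6k-2$, and
\[
\loc{Z_k}_0\le C\delta^{2-2k},\qquad\loc{S_k}_0\le C\delta^{1-2k}.
\]
For real $z$ the terms of $S_k$ are skew-adjoint.

For $k<n$, $\widehat H_k$ is $Z_k$ with the eliminated matrix elements removed. Thus $\widehat H=\cE+\sum_{k<n}\gamma^k\widehat H_k$ is an analytic local sum with terms of length at most $6n$, whose off-diagonal elements vanish unless $\xi-\xi'$ is resonant. With $S=S(\gamma)$,
\begin{equation}\label{hatH}
\loc{\widehat H-\cE}_0\le C\gamma,\qquad\loc S_{m_0+1}\le C\gamma^{1/2}.
\end{equation}

To bound the remainder, let $T_{i,k}$ be the coefficient of $g^k$ in $\e^{S(g)}(z_i\cN_i+G_i+gY_i)\e^{-S(g)}$, with the usual omission for $i=\max\La$. For $k\ge1$ it involves only the spins and fields in $[i-6k,i+6k]$. For $\abs g\le\delta^2$ we have $\loc{S(g)}_1\le C\delta$, so Lemma~\ref{lemLie} and Cauchy's estimate give $\norm{T_{i,k}}\le C\delta^{-2k}$. Therefore
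\begin{equation}\label{nf}
\e^SH\e^{-S}=\widehat H+\sum_i\sum_{k\ge n}\gamma^kT_{i,k},\qquad\norm{\gamma^kT_{i,k}}\le C\gamma^{k/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: level spacing.}
For a block $B$ let $\widehat H_B$ be the sum of the terms of $\widehat H$ whose interval meets $R\cap B$. These intervals lie in $B$. The remaining terms are diagonal and do not act on $R$; call their sum $\widehat H_\emptyset$. Thus $\widehat H=\widehat H_\emptyset+\sum_B\widehat H_B$.

Let $\cV_B\subset\R^B$ be the span of the resonant vectors supported in $B$. A \emph{sector} is a class of configurations in $\set{0,1}^B$ modulo $\cV_B$. Since $\dim\cV_B\le q$, the elements of a sector are determined by at most $q$ coordinates. So \emph{a sector has at most $2^q$ elements, whatever the value of $n$}. Its elements agree off $R$, and they span an invariant subspace of $\widehat H_B$.

Let $v\in\R^B$ have entries $2^{-1},2^{-2},\dots,2^{-\abs B}$. The numbers $v\cdot\xi$ are at least $2^{-n_*}$ apart. By \eqref{hatH}, for $w$ in the coarse cube, Lemma~\ref{lemCartan} applies to the restriction of $\widehat H_B(w+tv)$ to any sector with at least two elements, with $r=\delta/(50n)$ and $\eps=C\gamma/\delta$. Take $x=\gamma^{K_0-1}$, and call $w$ \emph{bad for $B$} if \eqref{sep} fails at $t=0$ in some sector. Given the coarse cube, this depends only on $(w_i)_{i\in B}$.

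A line with direction $v$ meets the coarse cube in a parameter interval of length at most $2\delta^2\le r/2$. By Fubini's theorem, the bad points occupy a fraction at most
\[
C\delta^{-3}x^{1/(2\cdot8^q)}\le C\gamma^{2p+2}
\]
of the projection of the cube to $\R^B$. Now fix an interval $B$ of length less than $n_*$ and the fields outside $B$, and sum over the coarse cubes in the remaining variables. The probability that \eqref{rank} holds, $B$ is a block, and $\omega$ is bad for $B$ is at most $C\rho^{n_*}\gamma^{2p+2}$.

Let $\cG$ be the event that \eqref{rank} holds and $\omega$ is bad for no block. Summing over the at most $n_*\abs\La$ intervals $B$ gives $\PP(\cG)\ge1-\gamma^{p+1}$.

\smallskip\noindent\emph{Step 4: diagonalization of the blocks.}
Let $w\in\cG$. In each sector choose an orthonormal eigenbasis of $\widehat H_B(w)$, and label it in any way by the configurations of that sector. On $\DD(w,\kappa)$ we have $\|\widehat H_B(z)-\widehat H_B(w)\|\le C\gamma x$. So \eqref{Riesz} provides an analytic $U_B(z)$ on $\cH_B$ that preserves the sectors, diagonalizes $\widehat H_B(z)$, is unitary for real $z$, and satisfies $\|U_B^{\pm1}\|\le2$. It commutes with $\cN_i$ for $i\notin R$, and hence with $\widehat H_\emptyset$. Set
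\[
\widehat U=\prod_BU_B,\qquad U_0=\e^{-S}\widehat U,\qquad D_0=\widehat H_\emptyset+\sum_BU_B^{-1}\widehat H_BU_B .
\]
Then (i) holds.

By \eqref{nf}, $V_0$ is the sum of the operators $\gamma^k\widehat U^{-1}T_{i,k}\widehat U$ with $k\ge n$. At most $13k$ blocks meet $[i-6k,i+6k]$. Such an operator therefore has norm at most $C4^{13k}\gamma^{k/2}$, and involves only an interval of length $13k+2n_*\le k\ell_0/n$. We assign it to an interval of length $\min\set{k\ell_0/n,\abs\La}\ge\ell_0$. Then
\[
\abs{V_0}_{m_0}\le C\abs\La\sum_{k\ge n}4^{13k}\gamma^{k/2-k/8}\le1,
\]
which is (ii). For real $z$, conjugation by $\widehat U$ preserves norms and enlarges intervals by at most $2n_*$. So (iv) and (v) follow from \eqref{hatH} and Lemma~\ref{lemLie}.

\smallskip\noindent\emph{Step 5: proof of (iii).}
For real $z$, $D_0(\xi)$ is an eigenvalue of $\widehat H$ with normalized eigenvector $\psi_\xi=\widehat Ue_\xi$. By the Hellmann-Feynman formula, \eqref{hatH}, and Cauchy's estimate,
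\[
\partial_{z_i}D_0(\xi)=\bar\xi_i+O(\gamma/\delta),\qquad\bar\xi_i=\scal{\psi_\xi,\cN_i\psi_\xi}.
\]
We have $\bar\xi_i=\xi_i$ for $i\notin R$. On a block, $\bar\xi|_B$ is a convex combination of elements of the sector of $\xi|_B$, so it lies in $\xi|_B+\cV_B$.

If $\xi$ and $\xi'$ differ at a site outside $R$, that site will do. Otherwise they agree off $R$ and differ in some block $B$. If they lie in different sectors of $B$, the distance from $(\xi-\xi')|_B$ to $\cV_B$ is at least $1/C$, because for given $n_*$ this distance takes finitely many values. Then $|\bar\xi_i-\bar\xi_i'|\ge1/C$ for some $i\in B$, which suffices.

Finally, suppose they lie in the same sector. We have $\widehat H_\emptyset(\xi)=\widehat H_\emptyset(\xi')$, and the other blocks do not involve the fields in $B$. So the derivative of $D_0(\xi)-D_0(\xi')$ in the direction $v$ has modulus at least $x\ge\kappa$, by \eqref{sep}. Since $\sum_iv_i\le1$, the same is true of some partial derivative.
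\end{proof}

\section{The multiscale iteration}\label{seciter}

\subsection{Scales and cubes}
With $c_0,K_0$ from Proposition~\ref{propinit}, choose in order
\[
\eta=\frac{c_0}{10^4p},\qquad s\in\N\text{ with }\pa{\tfrac34}^s\le\frac\eta4,\qquad\Theta=2s+\frac{11(s+1)}\eta,\qquad K_1=\frac{1000(p+K_0)}\eta .
\]
Then fix an admissible $\ell_0\ge2\cdot10^4(3/2)^sK_1/c_0$, and let $\ell_0\le\abs\La\le\gamma^{-p}$. Define
\[
\ell_{j+1}=\lfloor3\ell_j/2\rfloor,\qquad b_j=K_1\Gamma\pa{\tfrac43}^j,\qquad u_j=b_j+100\ell_j .
\]
Then $\frac75\le\ell_{j+1}/\ell_j\le\frac32$ and $\frac43\le u_{j+1}/u_j\le\frac32$. For small $\gamma$,
\begin{equation}\label{consts}
m_0\ell_j\ge10^4\pa{\tfrac32}^su_j,\qquad C\abs\La^4\kappa^{-3}\le\gamma^{p+1}\e^{\eta b_0/100}.
\end{equation}
The second inequality will absorb all constants and powers of $\abs\La$ and $\kappa$.

Let $j_*$ be the largest $j$ with $\ell_j\le\abs\La$, so that $j_*\le3p\Gamma$. The decay rates are
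\begin{equation}\label{mj}
m_{j+1}=m_j-\frac{m_0\ell_0/50+7b_j}{\ell_j}-500\eta .
\end{equation}
The total decrease for $j<j_*$ is at most $0.07m_0+147b_0/\ell_0+1500\eta p\Gamma\le m_0/2$. Hence $m_j\ge m_0/2$ for $j\le j_*$.

Let $a_j$ be the power of $2$ in $(\frac12\e^{-4u_j/5},\e^{-4u_j/5}]$. Let $Q_j$ be the dyadic cube of side $a_j$ containing $\omega$, let $w_j$ be its center, and let $Q_j^+=\bigcup_{z\in Q_j}\DD(z,a_j)$. We call $Q_j$ \emph{regular} if, for each $i$, its $i$-th side has measure at least $a_j^{11/10}$ under the law of $\omega_i$. There are $1/a_j$ possible sides, so
\begin{equation}\label{irreg}
\PP(Q_j\text{ is not regular})\le\abs\La a_j^{1/10}.
\end{equation}

\subsection{Heavy intervals and good cubes}
We define good cubes, and operators $D_j,V_j$ attached to them, by a simultaneous induction. The cube $Q_0$ is \emph{good} if it is regular and meets $\cG$. For each such cube we fix a point $w\in Q_0\cap\cG$, and take $U_0,D_0,V_0$ from Proposition~\ref{propinit}. Note that $Q_0^+\subset\DD(w,\kappa/2)$.

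An interval $J\subset\La$ has \emph{scale} $j$ if $\ell_j\le\abs J<\ell_{j+1}$. Its \emph{core} is obtained by removing $\lfloor\eta\ell_j\rfloor$ sites at each end. A \emph{transition in $J$} is a pair of configurations $\zeta\ne\zeta'$ that agree outside $J$.

Suppose $Q_j$ is good, $j\le j_*$, and $D_j$ has been constructed. Put $d_j(\zeta,\zeta')=D_j(\zeta)-D_j(\zeta')$. An interval $J$ of scale $j$ is \emph{heavy} for a pair of configurations $(\xi,\xi')$ if there is a transition $(\zeta,\zeta')$ in $J$ that coincides with $(\xi,\xi')$ on the core of $J$ and satisfies
\[
\abs{d_j(\zeta,\zeta')}<\e^{-\eta u_j}\quad\text{at }w_{j+1}.
\]
Given $Q_{j+1}$, this depends only on the restriction of $(\xi,\xi')$ to the core.

A \emph{packing} of an interval $I\subset\La$ for $(\xi,\xi')$ is a family of subintervals of $I$, all heavy for $(\xi,\xi')$, in which intervals of the same scale have disjoint cores. Let $\Phi_k(I;\xi,\xi')$ be the largest total length of a packing that uses only scales less than $k$. Thus $\Phi_0=0$, and $\Phi_k(I;\xi,\xi')$ is nondecreasing in $k$ and in $I$.

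The cube $Q_{j+1}$ is \emph{good} if $Q_j$ is good and:
\begin{itemize}
\item[(G1)] $Q_{j+1}$ is regular;
\item[(G2)] $\abs{d_j(\zeta,\zeta')}\ge\e^{-u_j}$ at $w_{j+1}$, for all transitions in intervals of scale $j$;
\item[(G3)] $\Phi_{j+1}(I;\xi,\xi')\le\Theta\abs I$ for all $I,\xi,\xi'$.
\end{itemize}

For a local sum we set
\begin{equation}\label{norm}
\norm X_{j,m}=\sum_I\max_{\xi,\xi'}\Big(\abs{X_I(\xi,\xi')}\exp\big(m\abs I-500\,\Phi_j(I;\xi,\xi')\big)\Big).
\end{equation}
This is nonincreasing in $j$ and nondecreasing in $m$. The operator norm of $X_I$ is at most $2^{\abs I}$ times its largest matrix element. Since $\Theta$ does not depend on $\gamma$, (G3) gives
\begin{equation}\label{compare}
\abs X_{m_0/3}\le\norm X_{j,m}\qquad\text{if $Q_j$ is good and $m\ge m_0/2$.}
\end{equation}

\begin{proposition}\label{propiter}
Let $1\le j\le j_*$ and let $Q_j$ be good. There are analytic local sums $A_{j-1},D_j,V_j$ on $Q_j^+$, determined by $Q_j$, with
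\[
\e^{A_{j-1}}(D_{j-1}+V_{j-1})\e^{-A_{j-1}}=D_j+V_j,
\]
and with the following properties.
\begin{enumerate}[(i)]
\item For real $z$, the terms of $D_j,V_j$ are self-adjoint and those of $A_{j-1}$ are skew-adjoint.
\item The terms of $V_j$ have length at least $\ell_j$. The terms of $D_j-D_{j-1}$ are the diagonal parts of the terms of $V_{j-1}$ of length less than $\ell_j$.
\item Throughout $Q_j^+$,
\[
\norm{V_j}_{j,m_j}\le1,\qquad\norm{D_j-D_0}_{j,m_j}\le\sum_{k<j}\e^{-b_k}\le1,\qquad\norm{A_{j-1}}_{j,m_j}\le\e^{-b_{j-1}}.
\]
\end{enumerate}
\end{proposition}

In the rest of this section we assume that $Q_j$ is good and that the construction has been carried out up to $j$. The required properties of $D_0$ and $V_0$ are part of Proposition~\ref{propinit}. By (ii), (iii) and \eqref{compare},
\begin{equation}\label{Ddiff}
\norm{D_j-D_k}\le\e^{-m_0\ell_k/3}\quad(k\le j),\qquad\norm{V_j}\le\e^{-m_0\ell_j/3}\qquad\text{on }Q_j^+ .
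\end{equation}

\begin{lemma}\label{lemden}
Let $\zeta\ne\zeta'$ and $d_j=d_j(\zeta,\zeta')$. For every $Q_{j+1}\subset Q_j$,
\begin{equation}\label{osc}
\abs{d_j(z)-d_j(w_{j+1})}\le\tfrac12\e^{-u_j}\qquad(z\in Q_{j+1}^+).
\end{equation}
Moreover, for all $x>0$,
\begin{equation}\label{Wegner}
\PP\big(\abs{d_j(\omega)}\le x\,\big|\,Q_j\big)\le x\,\e^{9u_j/10}.
\end{equation}
\end{lemma}

\begin{proof}
By Cauchy's estimate, the first and second derivatives of $d_0$ are at most $C\abs\La\kappa^{-2}$ on $Q_0^+$. For $k<j$, the operator $D_{k+1}-D_k$ is analytic on $Q_k^+$, with norm at most $\e^{-m_0\ell_k/3}\le\e^{-10u_k}$. So the first derivatives of $d_{k+1}-d_k$ are at most $\e^{-u_k}$ within distance $a_k/2$ of $Q_k$.

The left side of \eqref{osc} is thus at most $C\abs\La^2\kappa^{-2}a_{j+1}$. Since $a_{j+1}\le\e^{-16u_j/15}$, \eqref{osc} follows from \eqref{consts}.

For the site $i$ of Proposition~\ref{propinit}(iii), the same bounds give
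\[
\abs{\partial_{z_i}d_j}\ge\kappa-C\abs\La^2\kappa^{-2}a_0-\sum_k\e^{-u_k}\ge\kappa/2\qquad\text{on }Q_j .
\]
The function $d_j$ is real on $Q_j$. Conditioned on the regular cube $Q_j$, the fields are independent, with densities at most $\rho a_j^{-11/10}\le3\rho\,\e^{0.88u_j}$. Integrating over $\omega_i$ bounds the probability in \eqref{Wegner} by $12\rho\kappa^{-1}x\,\e^{0.88u_j}$, and \eqref{consts} finishes the proof.
\end{proof}

\subsection{Products}
Now let $j<j_*$ and let $Q_{j+1}$ be good.

\begin{lemma}\label{lemprod}
Let $X_1,X_2$ be single terms on intervals $I_1,I_2$ with $O=I_1\cap I_2\ne\emptyset$. Suppose $\abs{I_1}\ge\ell_j$, and either $\abs{I_2}\ge\ell_j$ or $X_2$ is diagonal. If the product is assigned to $I_1\cup I_2$, then for $m\ge m_0/2$,
\[
\norm{X_1X_2}_{j+1,m}\le\e^{-m\abs O/2}\norm{X_1}_{j+1,m}\norm{X_2}_{j+1,m}.
\]
The same holds for $X_2X_1$.
\end{lemma}

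\begin{proof}
Write $\Phi=\Phi_{j+1}$. If $X_2$ is diagonal and $I_2\subset I_1$, the claim follows because by (G3) the entries of $X_2$ are at most $\e^{-(m-500\Theta)\abs O}\norm{X_2}_{j+1,m}$. In all other cases, either $\abs O\ge\ell_j$, or $O$ contains an endpoint of $I_1$ and an endpoint of $I_2$.

In $(X_1X_2)(\xi,\xi')=\sum_\zeta X_1(\xi,\zeta)X_2(\zeta,\xi')$ we must have $\zeta=\xi$ outside $I_1$ and $\zeta=\xi'$ outside $I_2$. So there are at most $2^{\abs O}$ nonzero terms. We claim that for each of them
\begin{equation}\label{superadd}
\Phi(I_1;\xi,\zeta)+\Phi(I_2;\zeta,\xi')\le\Phi(I_1\cup I_2;\xi,\xi')+8\Theta\abs O/\eta .
\end{equation}

Take optimal packings for the two terms on the left, and discard the intervals whose core meets $O$. On $I_1\setminus O$ we have $(\xi,\zeta)=(\xi,\xi')$, and on $I_2\setminus O$ we have $(\zeta,\xi')=(\xi,\xi')$. These two sets are disjoint, so the remaining intervals form a packing of $I_1\cup I_2$ for $(\xi,\xi')$.

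Let $J$ be a discarded interval, of scale $k\le j$. If $\abs O\ge\ell_j$, then $\abs J\le\frac32\abs O$. Otherwise $O$ stretches from an endpoint of $J$ to its core, so $\abs O>\eta\ell_k$. In both cases $\abs J\le3\abs O/(2\eta)$. All discarded intervals thus lie in one interval of length at most $4\abs O/\eta$. By (G3), those from either packing have total length at most $4\Theta\abs O/\eta$. This proves \eqref{superadd}.

Since $\abs{I_1}+\abs{I_2}=\abs{I_1\cup I_2}+\abs O$, we obtain the desired bound with the factor $\exp\big(-(m-\ln2-4000\Theta/\eta)\abs O\big)$. For small $\gamma$ this is at most $\e^{-m\abs O/2}$. The proof for $X_2X_1$ is the same.
\end{proof}

If $\abs{I_1},\abs{I_2}\ge\ell_j$, then
\[
\ell_{j+1}-\abs{I_1\cup I_2}\le\min\set{\ell_j/2,\ \abs O-\ell_j/2}\le\abs O/2 .
\]
The gain in Lemma~\ref{lemprod} therefore pays for assigning the product to a subinterval of $\La$ of length $\max\set{\abs{I_1\cup I_2},\ell_{j+1}}$ containing $I_1\cup I_2$. With this convention, if all terms of $X$ and $X'$ have length at least $\ell_j$, then all terms of $[X,X']$ have length at least $\ell_{j+1}$, and
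\begin{equation}\label{comm}
\norm{[X,X']}_{j+1,m}\le2\norm X_{j+1,m}\norm{X'}_{j+1,m}.
\end{equation}

\subsection{The inductive step}
Write $V_j=V^{\rm d}+V^{\rm o}+V^{\rm l}$, where $V^{\rm l}$ consists of the terms of length at least $\ell_{j+1}$, and $V^{\rm d},V^{\rm o}$ are the diagonal and off-diagonal parts of the other terms. On $Q_{j+1}^+$ define $A_j$ by dividing each nonzero matrix element $V^{\rm o}(\xi,\xi')$ by $d_j(\xi,\xi')$. The denominators do not vanish, by (G2) and \eqref{osc}, and $[A_j,D_j]=-V^{\rm o}$.

\begin{lemma}\label{lemgen}
$A_j$ is an analytic local sum whose terms have length at least $\ell_j$ and are skew-adjoint for real $z$. It satisfies
\[
\norm{A_j}_{j+1,m_j}\le\exp\pa{m_0\ell_0/50+6b_j+500\eta\ell_j}.
\]
\end{lemma}

\begin{proof}
Write $m=m_j$, and consider the term of $V^{\rm o}$ on an interval $I$, which has scale $j$. Split it into a \emph{heavy} part, containing the matrix elements $(\xi,\xi')$ for which $I$ is heavy, and a \emph{light} part containing the others. Both parts have support $I$ and are self-adjoint for real $z$. Let $X$ be one of them, and set $\vartheta=\frac12\e^{-u_j}$ in the heavy case and $\vartheta=\frac12\e^{-\eta u_j}$ in the light case. By (G2), the definition of heavy, and \eqref{osc}, we have $\abs{d_j}\ge\vartheta$ on $Q_{j+1}^+$ for the pairs occurring in $X$.

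Let
\[
r=\ell_0/200+\big\lceil\tfrac2m\ln(8/\vartheta)\big\rceil,\qquad I^+=\set{i\in\La:\dist(i,I)\le r},
\]
so that $\e^{-mr/2}\le\vartheta/8$. Let $D'$ be the sum of the terms of $D_j$ that meet $I$ and are not contained in $I^+$. None of them belongs to $D_0$, so $\norm{D'}_{j+1,m}\le1$. Each of them overlaps $I^+$ in more than $r$ sites. In particular, by (G3), the entries of $D'$ are at most $\vartheta/8$.

For the pairs occurring in $X$, the function
\[
d'(\xi,\xi')=d_j(\xi,\xi')-\big(D'(\xi)-D'(\xi')\big)
\]
involves only the spins and fields in $I^+$, and $\abs{d'}\ge\vartheta/2$. Let $\mathsf T$ denote division of matrix elements by $d'$. The contribution of $X$ to $A_j$ is the geometric series
\[
\sum_{k\ge0}(-\mathsf T\ad_{D'})^k\,\mathsf TX .
\]
Here $\mathsf TX$ is assigned to $I^+$, and commutators with the terms of $D'$ are assigned to unions. All intervals that arise contain $I^+$, so $\mathsf T$ preserves supports. For real $z$ all terms are skew-adjoint, since $d'$ is real and antisymmetric.

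By Lemma~\ref{lemprod}, each application of $\mathsf T\ad_{D'}$ multiplies the norm $\norm\cdot_{j+1,m}$ by at most $4\vartheta^{-1}\e^{-mr/2}\le\frac12$. The series therefore has norm at most
\[
4\vartheta^{-1}\e^{2mr}\norm X_{j+1,m}\le C\e^{m_0\ell_0/50}\,\vartheta^{-5}\norm X_{j+1,m}.
\]

In the light case $\vartheta^{-5}\le32\,\e^{5b_j+500\eta\ell_j}$. In the heavy case $\vartheta^{-5}=32\,\e^{5b_j+500\ell_j}$, but $I$ itself can be added to any packing by smaller scales. Thus $\Phi_{j+1}(I;\xi,\xi')\ge\Phi_j(I;\xi,\xi')+\ell_j$ for the pairs occurring in $X$, and
\[
\norm X_{j+1,m}\le\e^{-500\ell_j}\norm X_{j,m}.
\]
Summing over $X$, and using $\norm{V_j}_{j,m}\le1$ and $C\le\e^{b_j}$, proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{propiter}]
Since $[A_j,D_j]=-V^{\rm o}$, we have $\e^{A_j}(D_j+V_j)\e^{-A_j}=D_{j+1}+V_{j+1}$ with
\[
D_{j+1}=D_j+V^{\rm d},\qquad V_{j+1}=V^{\rm l}+\sum_{k\ge1}\ad_{A_j}^k\pa{\frac{V_j}{k!}-\frac{V^{\rm o}}{(k+1)!}}.
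\]
The commutators are assigned to intervals as in \eqref{comm}, which gives (i) and (ii).

All terms of $A_j$ and $V_j$ have length at least $\ell_j$. Lowering the rate from $m_j$ to $m_{j+1}$ therefore multiplies their norms by at most $\e^{-(m_j-m_{j+1})\ell_j}$. By \eqref{mj} and Lemma~\ref{lemgen},
\[
\norm{A_j}_{j+1,m_{j+1}}\le\e^{-b_j},\qquad\norm{V_j}_{j+1,m_{j+1}}\le\e^{-b_j}.
\]
By \eqref{comm} the series converges uniformly on $Q_{j+1}^+$, and (iii) holds for $j+1$.
\end{proof}

\section{Complete localization}\label{secCL}

\begin{proposition}\label{propprob}
The cube $Q_{j_*+1}$ is good with probability at least $1-\gamma^p$.
\end{proposition}

\begin{proof}
The terms of $D_j$ have length less than $\ell_j$. So, given a good $Q_j$ and a transition $(\zeta,\zeta')$ in any interval $J$, the function $d_j(\zeta,\zeta')$ involves only the spins and fields within distance $\ell_j$ of $J$. We use this fact twice.

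\smallskip\noindent\emph{Conditions (G1) and (G2).}
The transitions in intervals of scale $j$ give rise to at most $\abs\La^22^{5\ell_j}$ different functions $d_j$. If (G2) fails, one of them satisfies $\abs{d_j(\omega)}\le2\e^{-u_j}$, by \eqref{osc}. By \eqref{Wegner}, given a good $Q_j$, this has probability at most
\[
2\abs\La^22^{5\ell_j}\e^{-u_j/10}\le2\abs\La^2\e^{-b_j/10}.
\]
The sum over $j$ of this bound and of \eqref{irreg} is at most $\gamma^{p+1}$, by \eqref{consts}.

\smallskip\noindent\emph{A joint estimate for heavy intervals.}
Fix a pair $(\xi,\xi')$. For an interval $J$ of scale $k=k(J)$, let $\cA(J)$ be the event that $Q_k$ is good and $J$ is heavy for $(\xi,\xi')$. It is determined by $Q_{k+1}$. Call a family $\cJ$ of intervals \emph{sparse} if all its scales are at least $s$ and congruent modulo $s+1$, and any two of its members of the same scale $k$ are more than $2\ell_k$ apart. We claim that for sparse families
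\begin{equation}\label{joint}
\PP\Big(\bigcap_{J\in\cJ}\cA(J)\Big)\le\prod_{J\in\cJ}\e^{-\eta u_{k(J)}/2}.
\end{equation}

Let $k$ be the largest scale in $\cJ$, and condition on $Q_{k-s}$. This determines the events for all smaller scales in $\cJ$. We may assume that $Q_{k-s}$ is good, since otherwise no event of scale $k$ occurs. If $Q_k$ is good, then \eqref{Ddiff} and \eqref{consts} give
\[
\abs{d_k(\omega)-d_{k-s}(\omega)}\le2\e^{-m_0\ell_{k-s}/3}\le\tfrac12\e^{-u_k}.
\]
Together with \eqref{osc}, this shows that for $J$ of scale $k$, $\cA(J)$ implies the following event $\cA'(J)$: some transition in $J$ that coincides with $(\xi,\xi')$ on the core satisfies $\abs{d_{k-s}(\omega)}\le2\e^{-\eta u_k}$.

The functions $d_{k-s}$ are fixed by the conditioning. The events $\cA'(J)$, for the members of $\cJ$ of scale $k$, involve disjoint sets of fields, so they are conditionally independent. Since $\ell_{k-s}\le\eta\ell_k/4$, the number of functions $d_{k-s}$ entering $\cA'(J)$ is at most
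\[
4^{2\eta\ell_k}\,2^{2\ell_{k-s}}\le\e^{4\eta\ell_k}\le\e^{\eta u_k/25}.
\]
Since also $u_{k-s}\le\eta u_k/4$, \eqref{Wegner} yields
\[
\PP\big(\cA'(J)\,\big|\,Q_{k-s}\big)\le2\e^{\eta u_k(1/25-1+1/4)}\le\e^{-\eta u_k/2}.
\]
Induction on the number of scales in $\cJ$ proves \eqref{joint}.

\smallskip\noindent\emph{Condition (G3).}
Suppose that for some $j$ the cube $Q_j$ is good and (G3) fails. Then some interval $I$ has a packing of total length greater than $\Theta\abs I$, for some pair $(\xi,\xi')$.

A core contains at least half of its interval, so each scale contributes at most $2\abs I$. Discard the scales below $s$, and keep the best residue class of scales modulo $s+1$. In each remaining scale, order the intervals by their cores and keep every seventh one, again choosing the best class. The result is a sparse family $\cJ$ of heavy subintervals of $I$ with
\[
\sum_{J\in\cJ}\ell_{k(J)}\ge\frac23\cdot\frac{(\Theta-2s)\abs I}{7(s+1)}\ge\frac{\abs I}\eta .
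\]

Because $u_k\ge100\ell_k$ and $u_k\ge b_0$, the right side of \eqref{joint} for such a family is at most $\e^{-25\abs I}\e^{-\eta b_0\#\cJ/4}$. There are at most $\abs\La^2$ intervals $I$, and $4^{\abs I}$ restrictions of $(\xi,\xi')$ to $I$. Summing also over the nonempty families $\cJ$, we bound the probability that (G3) ever fails by
\[
\abs\La^2\Big(\big(1+\e^{-\eta b_0/4}\big)^{\abs\La^2}-1\Big)\le2\abs\La^4\e^{-\eta b_0/4}\le\gamma^{p+1}.
\]
Adding $\PP(\cG^c)$, the total probability of failure is at most $3\gamma^{p+1}\le\gamma^p$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmCL}]
We take $\ell_*=40\ell_0$ and $c=c_0/20$.

If $\abs\La<\ell_0$, every unitary on $\cH_\La$ satisfies \eqref{CL}. The spectrum is almost surely simple, because its discriminant is a polynomial in $\omega$ that does not vanish at $\omega_i=t2^i$ for large $t$. Outside an event of probability $C\gamma^{1/4}$, the gaps of $\cE(\omega)$ exceed $\gamma^{1/4}$, and then \eqref{Riesz} gives \eqref{close}.

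Now let $\abs\La\ge\ell_0$, suppose that $Q_{j_*+1}$ is good, and evaluate everything at $z=\omega$. Put $j=j_*$. Since $\La$ has scale $j$, (G2) and \eqref{osc} show that the entries of $D_j$ are at least $\frac12\e^{-u_j}$ apart. By \eqref{Ddiff} and \eqref{Riesz}, $D_j+V_j$ has simple spectrum and is diagonalized by a unitary within $C2^{\abs\La}\e^{u_j-m_0\ell_j/3}$ of the identity. By \eqref{consts} we can write this unitary as $\e^{-A_j}$, with $A_j$ skew-adjoint and $\norm{A_j}\le\e^{-3m_0\ell_j/10}$.

We regard $A_{j_*}$ as a single term on $\La$, and recall that $\abs\La\le\frac32\ell_{j_*}$. Together with Proposition~\ref{propiter}(iii) and \eqref{compare}, this gives
\begin{equation}\label{Aj}
\abs{A_k}_{m_0/10}\le\e^{-b_k}\qquad(0\le k\le j_*).
\end{equation}

The unitary $U=U_0\e^{-A_0}\cdots\e^{-A_{j_*}}$ diagonalizes $H^\La$. Starting from Proposition~\ref{propinit}(iv), apply Lemma~\ref{lemLie} to $A_0,A_1,\dots$ in turn, with $\eps=2^{-k}$ for $A_k$. As $\prod_k(1+2^{k+2}\e^{-b_k})\le2$, we find that $U^*\sigma_i^aU$ is a local sum whose intervals contain $i$, with
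\[
\abs{U^*\sigma_i^aU}_{m_0/10-2}\le2\e^{m_0\ell_0}.
\]
For $\abs{i-k}\ge\ell_*$ it follows that
\[
\norm{[U^*\sigma_i^aU,\sigma_k^b]}\le4\e^{m_0\ell_0-(m_0/10-2)\abs{i-k}}\le\e^{-m_0\abs{i-k}/20}.
\]
Lemma~\ref{lemtrace} now gives Property CL, and Proposition~\ref{propprob} gives its probability.

Finally, $\norm{U-U_0}\le\sum_k\norm{A_k}\le\gamma$ by \eqref{Aj}. The points $\omega$ and $w$ both lie in $Q_0$, so $R(\omega)=R(w)$. Hence \eqref{close} follows from Proposition~\ref{propinit}(v).
\end{proof}

\section{Dynamical consequences}\label{secdyn}

\subsection{Dynamical clustering}

\begin{proof}[Proof of Corollary~\ref{corclust}]
Up to a phase, $\psi=Ue_\xi$ for some $\xi$. Let $D=U^*H^\La U$. Replace $U^*XU$ and $U^*X'U$ by their approximations $Z$ and $Z'$ from \eqref{CL}. With an error of at most $4\e^{-mr}\norm X\norm{X'}$, the expression to be estimated becomes
\[
\sum_{\zeta\ne\xi}Z(\xi,\zeta)\,\e^{it(D(\xi)-D(\zeta))}\,Z'(\zeta,\xi).
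\]
Every term vanishes, because $Z$ and $Z'$ have disjoint supports.
\end{proof}

\subsection{The logarithmic light cone}
A localized interval acts as a barrier, whatever lies on its two sides.

\begin{lemma}\label{lembar}
Let $\La\subset[-L,L]$, and suppose $H^\La$ has Property CL. Let $r\ge\max\set{\ell_*,3}$ be an integer with $\abs\La\ge5r$. If $X$ and $X'$ are supported outside $\La$, on opposite sides, then
\[
\norm{[\tau_t(X),X']}\le C\abs\La\abs t\e^{-mr}\norm X\norm{X'}.
\]
The fields outside $\La$ may be arbitrary real numbers.
\end{lemma}

\begin{proof}
By symmetry we take $X$ on the left. Both observables commute with $U$, so we may replace $H$ by $U^*HU$. Write
\[
H=H_{\rm left}+g_-+H^\La+g_++H_{\rm right},
\]
where $g_\pm$ are the two bond terms crossing the boundary of $\La$. Conjugation by $U$ does not change $H_{\rm left}$ and $H_{\rm right}$. Also $U^*H^\La U=\sum_i\diag(U^*h_iU)$, the sum being over the terms of $H^\La$.

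Replace $U^*g_\pm U$ and each $U^*h_iU$ by their approximations from \eqref{CL}. We obtain a self-adjoint $H'$ with $\norm{U^*HU-H'}\le C\abs\La\e^{-mr}$. It consists of $H_{\rm left}$, $H_{\rm right}$, two operators $g'_\pm$ reaching $r+1$ sites into $\La$, and diagonal terms inside $\La$ of length at most $2r+2$.

Let $H_-'$ be the sum of $H_{\rm left}$, $g_-'$, and the diagonal terms that meet the support of $g_-'$. Since $\abs\La\ge4r+3$, the operator $H'-H_-'$ commutes with $H_-'$ and with $X$. So $\e^{itH'}X\e^{-itH'}=\e^{itH_-'}X\e^{-itH_-'}$, which commutes with $X'$. Duhamel's formula completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmcone}]
Apply Theorem~\ref{thmCL}, with $2p+1$ in place of $p$, to the intervals of length at most $\gamma^{-p}$ adjacent to $\cS$ on either side. With probability at least $1-2\gamma^{p+1}$ all of them have Property CL.

The map $\Pi_{\cS_\ell}$ is the composition of two averages of unitary conjugations, over the spins to the left and to the right of $\cS_\ell$. If $[-L,L]$ has no spins on one of these sides, that average is omitted. Lemma~\ref{lembar}, for the adjacent intervals of length $\ell$, bounds the left side of \eqref{cone} by $C\ell\abs t\e^{-m\lfloor\ell/5\rfloor}\norm X$. This gives \eqref{cone} after adjusting $c$ and $\ell_*$.
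\end{proof}

\begin{proof}[Proof of Corollary~\ref{corgrow}]
For large $\ell$ divide the Hamiltonian by $\lambda_\ell=\lambda(1+\ell)^\eps$. On each of the intervals $\pm(\ell/4,\ell/2]$ it then has the form \eqref{H}, with $\gamma=(\lambda_\ell\Delta)^{-1}$ and with $4^\eps\rho$ in place of $\rho$. Theorem~\ref{thmCL} with $p=1+2/\eps$ shows that Property CL fails there with probability $O(\ell^{-2})$.

By the Borel-Cantelli lemma, almost surely both intervals have Property CL for all large $\ell$. For large $\ell$ they also separate $\cS$ from the complement of $\cS_\ell$. The preceding proof then gives the bound $C\ell\lambda_\ell\abs t\gamma^{c\ell/25}\norm X$, which is eventually at most $\abs t\e^{-\ell}\norm X$.
\end{proof}

\subsection{Absence of relaxation and transport}

\begin{proof}[Proof of Theorem~\ref{thmmem}]
Let $r=2\lceil\gamma^{-p-1}\rceil$ and $\La=[i-r-2,i+r+2]\cap[-L,L]$. By Theorem~\ref{thmCL}, with $p+2$ in place of $p$, we may assume that $H^\La$ has Property CL. Write $F_n=[i-n,i+n]$.

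At most two terms of $H-H^\La$ meet $\La$, and they do not meet $F_r$. So if $Z$ has support $\La$ and is within $C\e^{-m(r/2-1)}$ of an observable with support $F_r$, then for small $\gamma$,
\begin{equation}\label{leak}
T\norm{[H-H^\La,Z]}\le\gamma .
\end{equation}
This applies to $Z=U\cN_iU^*$, which commutes with $H^\La$. Hence
\[
\sup_{\abs t\le T}\norm{\tau_t(\cN_i)-\cN_i}\le2\norm{U\cN_iU^*-\cN_i}+\gamma .
\]
The left side never exceeds $1$, so \eqref{mem} follows from \eqref{close}.

To prove \eqref{transp}, let $M_k$, $k\in\La$, be the terms $h_k$ of $H^\La$, or the operators $\cN_k$ in the second case. Let $M_-$ and $M_+$ be their sums over $k\le i$ and $k>i$. The operator $M_-+M_+$ commutes with $H^\La$, which has simple spectrum, so $U^*(M_-+M_+)U$ is diagonal. With $\mathsf PX=X-\diag X$, we can thus define
\[
Z_0=\mathsf P(U^*M_-U)=-\mathsf P(U^*M_+U).
\]

The map $\mathsf P$ has norm at most $2$ and commutes with every $\Pi_F$. Let $n>\ell_*$, apply \eqref{CL} to each $M_k$, and sum the geometric series. The first expression for $Z_0$ shows that $\Pi_{(-\infty,i+n]}$ changes it by at most $C\e^{-m(n-1)}$. The second shows the same for $\Pi_{[i-n,\infty)}$. Therefore
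\begin{equation}\label{Z0}
\norm{Z_0-\Pi_{F_n}Z_0}\le C\e^{-m(n-1)}.
\end{equation}

Take $n=\ell_*+1$. The map $\mathsf P\Pi_{F_n}$ annihilates observables supported outside $F_n$. By \eqref{CL}, $\norm{\mathsf P\Pi_{F_n}(U^*M_kU)}$ decays geometrically in $\abs{k-i}$ once $\abs{k-i}>2\ell_*+2$. Together with \eqref{Z0}, this gives $\norm{Z_0}\le C$.

By \eqref{Z0} with $n=r/2$ and \eqref{CL}, the estimate \eqref{leak} applies to $Z=UZ_0U^*$. The operator $M_--Z=U\diag(U^*M_-U)U^*$ commutes with $H^\La$. Moreover $[H,M]=[H^\La,M_-]$, since both sides equal $[h_{i+1},h_i]$ for the energy and $\gamma[Y_i,\cN_i]$ for the spin (and both vanish if $i=L$). Hence
\[
[H,M-Z]=-[H-H^\La,Z].
\]
We conclude that $\norm{\tau_t(M)-M}\le2\norm Z+\gamma\le C$ for $\abs t\le T$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ADHH} D. Abanin, W. De Roeck, W. W. Ho and F. Huveneers, \emph{A rigorous theory of many-body prethermalization for periodically driven and closed quantum systems}, Commun. Math. Phys. \textbf{354} (2017), 809--827.

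\bibitem{And} P. W. Anderson, \emph{Absence of diffusion in certain random lattices}, Phys. Rev. \textbf{109} (1958), 1492--1505.

\bibitem{BAA} D. M. Basko, I. L. Aleiner and B. L. Altshuler, \emph{Metal-insulator transition in a weakly interacting many-electron system with localized single-particle states}, Ann. Phys. \textbf{321} (2006), 1126--1205.

\bibitem{BW} V. Beaud and S. Warzel, \emph{Low-energy Fock-space localization for attractive hard-core particles in disorder}, Ann. Henri Poincar\'e \textbf{18} (2017), 3143--3166.

\bibitem{BHV} S. Bravyi, M. B. Hastings and F. Verstraete, \emph{Lieb-Robinson bounds and the generation of correlations and topological quantum order}, Phys. Rev. Lett. \textbf{97} (2006), 050401.

\bibitem{CC} P. J. D. Crowley and A. Chandran, \emph{A constructive theory of the numerically accessible many-body localized to thermal crossover}, arXiv:2012.14393.

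\bibitem{DGHP} W. De Roeck, L. Giacomin, F. Huveneers and O. Pro\'sniak, \emph{Absence of normal heat conduction in strongly disordered interacting quantum chains}, arXiv:2408.04338.

\bibitem{DHMP} W. De Roeck, F. Huveneers, B. Meeus and O. A. Pro\'sniak, \emph{Rigorous and simple results on very slow thermalization, or quasi-localization, of the disordered quantum chain}, arXiv:2308.08462.

\bibitem{DE} A. Dietlein and A. Elgart, \emph{Level spacing and Poisson statistics for continuum random Schr\"odinger operators}, arXiv:1712.03925.

\bibitem{EK1} A. Elgart and A. Klein, \emph{Localization phenomena in the random XXZ spin chain}, arXiv:2502.01831.

\bibitem{EK2} A. Elgart and A. Klein, \emph{Many-body localization for the random XXZ spin chain in fixed energy intervals}, arXiv:2602.01441.

\bibitem{EKS1} A. Elgart, A. Klein and G. Stolz, \emph{Many-body localization in the droplet spectrum of the random XXZ quantum spin chain}, J. Funct. Anal. \textbf{275} (2018), 211--258.

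\bibitem{EKS2} A. Elgart, A. Klein and G. Stolz, \emph{Manifestations of dynamical localization in the disordered XXZ spin chain}, Commun. Math. Phys. \textbf{361} (2018), 1083--1113.

\bibitem{GMP} I. V. Gornyi, A. D. Mirlin and D. G. Polyakov, \emph{Interacting electrons in disordered wires: Anderson localization and low-$T$ transport}, Phys. Rev. Lett. \textbf{95} (2005), 206603.

\bibitem{HNO} D. A. Huse, R. Nandkishore and V. Oganesyan, \emph{Phenomenology of fully many-body-localized systems}, Phys. Rev. B \textbf{90} (2014), 174202.

\bibitem{Huv} F. Huveneers, \emph{Many-body localization: an introduction for mathematicians}, arXiv:2609.39462.

\bibitem{Imb} J. Z. Imbrie, \emph{On many-body localization for quantum spin chains}, J. Stat. Phys. \textbf{163} (2016), 998--1048.

\bibitem{IM} J. Z. Imbrie and R. Mavi, \emph{Level spacing for non-monotone Anderson models}, arXiv:1506.06692.

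\bibitem{SS} A. Scardicchio and S. L. Sondhi, \emph{On rare nonresonant regions and subdiffusive transport in an interacting disordered quantum chain}, arXiv:2609.13834.

\bibitem{SP} D. Sels and A. Polkovnikov, \emph{Dynamical obstruction to localization in a disordered spin chain}, Phys. Rev. E \textbf{104} (2021), 054105.

\bibitem{SPA} M. Serbyn, Z. Papi\'c and D. A. Abanin, \emph{Local conservation laws and the structure of the many-body localized states}, Phys. Rev. Lett. \textbf{111} (2013), 127201.

\bibitem{SBPV} J. \v Suntajs, J. Bon\v ca, T. Prosen and L. Vidmar, \emph{Quantum chaos challenges many-body localization}, Phys. Rev. E \textbf{102} (2020), 062144.

\end{thebibliography}

\end{document}
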